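\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\ok{{\cal O}}
\newcommand\red{{\rm red}}
\newcommand\re{\mathop{\rm Re}\nolimits}
\newcommand\we{\wedge}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{dfn}{Definition}
\newtheorem{rk}{Remark}
\newenvironment{proof}{\noindent\textbf{Proof.} }{\hfill$\square$\medskip}

\begin{document}

\title{\bf Normal bundles of canonical curves and\\
Gromov--Witten invariants of surfaces\\ of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Gromov--Witten invariants of a minimal surface of general
type with $p_g>0$ are the local invariants of a single spin curve, of genus
$K^2+1$ and parity $\chi(\ok)$. This is the conjecture of Kiem and Li, which
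grew out of work of Lee--Parker and Maulik--Pandharipande. No assumption is
made on the canonical curve. We dilate the normal directions to its components
and then deform its neighborhood until the curve is
smooth.\footnote{MSC-2020: 14N35, 53D45, 14J29; 32Q65, 32G05.}
\end{abstract}

\section*{Introduction}

Let $X$ be a minimal complex surface of general type with $p_g>0$, and let $K$
be its canonical class. A {\it canonical curve\/} is the zero divisor $Z$ of a
non-zero holomorphic 2-form $s$. It can be singular, reducible and non-reduced.

J.~Lee \cite{L1} used $s$ to build an almost complex structure whose closed
pseudoholomorphic curves (PH-curves) in $(1,1)$-classes all lie in $Z$. If $Z$
is smooth, its normal bundle is a theta characteristic. Lee and Parker
\cite{LP} proved that the Gromov--Witten invariants of $X$ are then local
invariants of this spin curve. Kiem and Li \cite{KL1,KL2} gave an algebraic
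version of this localization.

Maulik and Pandharipande \cite{MP} proposed universal formulae in the classes
$K$ and $2K$. Kiem and Li conjectured that smoothness of $Z$ is irrelevant in
all degrees. The invariants of $X$ should vanish outside the multiples of $K$.
In these classes they should equal the invariants of a spin curve of genus
$K^2+1$ and parity $\chi(\ok_X)$, even if $X$ contains no such curve.

We prove this conjecture in all genera and degrees, with arbitrary descendant
insertions (Theorem \ref{main}). Local invariants are understood as in
\cite{LP}. It follows that the invariants of $X$ are determined by its
cohomology ring and canonical class. We do not treat $p_g=0$, and we do not
compute new invariants of spin curves.

The method comes from Kruglikov's paper \cite{Kr}. He dilates the normal
directions to a PH-submanifold and obtains in the limit an almost complex
structure NB-II on the normal bundle. Over a curve this is a holomorphic
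structure NB-I plus an antilinear term. From it he derives normal forms along
the curve and a criterion for its rigidity. Related rescalings are used in
\cite{T,DW}.

We apply the dilation to the complex structure and the 2-form together, along
components of $Z$ of any multiplicity. This brings a neighborhood of $Z$ to a
fibered normal form (\S\ref{sec2}). In that form the splitting of multiple
components is a holomorphic Fredholm problem, of index at least
$\frac12(Z-Z_\red)\cdot Z_\red$. This number is positive, so the neighborhood
can be deformed until the canonical curve is smooth (\S\ref{sec3}). A second
dilation gives the spin curve (\S\ref{sec4}).

To our recollection, the proposal to deform only a neighborhood of $Z$, along
with the case of reduced $Z$, goes back to \cite{KL1}. We claim no novelty for
that case, nor for Lemmas \ref{confine} and \ref{sign}, which are due to Lee
and Parker. The new part is the treatment of multiple components, for which we
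know no earlier general result. It cannot be avoided by deforming $X$: in
\S\ref{sec5} we give a rigid surface all of whose canonical curves are
non-reduced.

Appendix \ref{appA} proves the classical normal form of a 1-form near a
multiple zero, in the Banach space version that we need.

\section{Canonical pairs and local invariants}\label{sec1}

In \S\S\ref{sec1}--\ref{sec4}, $(X,\omega)$ is a closed symplectic 4-manifold.
Stable maps have connected domains, genus $g$, $n$ marked points and class
$\beta\neq0$. An {\it insertion\/} $\Gamma$ is a product of cotangent classes
$\psi_i$, classes ${\rm ev}_i^*\gamma_i$ with $\gamma_i\in H^*(X)$, and possibly
a class pulled back from $\overline{\cal M}_{g,n}$. We use two standard
properties of the virtual fundamental class (\cite{P}, \cite[\S2]{IP},
\cite{LP}).
\begin{itemize}
\item[(V1)] For an $\omega$-tame $J$, every open and closed subset of the moduli
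space of stable maps has a contribution to the invariant
$\langle\Gamma\rangle^X_{g,\beta}$. Contributions are additive and depend only
on $J$ near the images of the maps in the subset. A regular embedded curve of
index zero contributes its sign to $\langle1\rangle^X_{g,\beta}$.
\item[(V2)] The contribution is constant along a path of tame structures, if the
subsets form an open and closed part of the moduli space over the path.
\end{itemize}
Tame structures given on a compact domain will be extended to $X$ without
comment. For projective $X$ the invariants agree with the algebraic ones
\cite{LT}.

\begin{dfn}
A {\em canonical pair\/} $(I,s)$ consists of an integrable $\omega$-tame complex
structure $I$ on an open set $U\subset X$ and a holomorphic 2-form $s$ whose
zero divisor $Z$ is compact. We identify pairs that agree near $Z$. A
{\em path\/} is a $C^\infty$-continuous family $(I_t,s_t)$ on a fixed open set,
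over a closed interval, such that all $Z_t$ lie in one compact subset.
\end{dfn}

The structure $I$ need not extend to an integrable structure on $X$.

Choose an $I$-Hermitian metric and define an endomorphism $A$ by
$\langle A\xi,\xi'\rangle=\re s(\xi,\xi')$. Then $AI=-IA$ and $A^2=-|A|^2$, where
$|A|$ is the pointwise operator norm. So we get an almost complex structure
$J_s$ with
\begin{equation}\label{Js}
J_s=\frac{I+A}{\sqrt{1+|A|^2}},\qquad
\re s(\xi,J_s\xi)=\frac{|A|^2|\xi|^2}{\sqrt{1+|A|^2}}.
\end{equation}
Up to normalization this is the structure of \cite{L1}. It equals $I$ along $Z$,
so it is tame near $Z$.

\begin{lem}\label{confine}
A non-constant stable $J_s$-holomorphic map $u$ into $U$ with
$\int u^*\re s=0$ has image in $Z$. This applies to all non-constant maps into a
regular neighborhood of $Z$.
\end{lem}

\begin{proof}
By (\ref{Js}) the form $u^*\re s$ is non-negative, and positive wherever
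$du\ne0$ and $s\ne0$. So the non-constant components map to $Z$, and the
constant ones do by connectedness. The form $s$ is closed and restricts to zero
on $Z$. Hence it has no periods in a neighborhood that retracts to $Z$.
\end{proof}

Thus the stable maps into $Z$ form an open and closed subset of the moduli
space. We denote its contribution by $\langle\Gamma\rangle^{I,s}_{g,\beta}$. By
(V2) it is unchanged if we vary the metric or multiply $s$ by a non-zero
constant. The same holds for the part of it that comes from a given homology
class in $Z$.

\begin{prop}\label{invar}
The numbers $\langle\Gamma\rangle^{I,s}_{g,\beta}$ are constant along paths of
canonical pairs.
\end{prop}

\begin{proof}
Fix $g,n,\beta$ and a parameter value $t_0$. Put $J_{t,\theta}=J_{e^{i\theta}s_t}$.
Let $V$ be a compact regular neighborhood of $Z_{t_0}$ on which all
$J_{t_0,\theta}$ are tame. For $t$ near $t_0$ the structures $J_{t,\theta}$ are
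tame on $V$, and $Z_t$ lies in the interior of $V$.

At $t=t_0$ every stable map into $V$ lies in $Z_{t_0}$. By Gromov compactness,
for $t$ near $t_0$ and all $\theta$, no stable map into $V$ of our type meets
$\partial V$. So these maps form an open and closed subset of the parametrized
moduli space. It splits according to the class $b\in H_2(V)$, and finitely many
$b$ occur. By (V2) the contribution $N_b$ of each part is independent of
$(t,\theta)$.

The form $s_t$ may have periods in $V$. But for given $t$ and $b$ we can choose
$\theta$ with $\re\bigl(e^{i\theta}\int_bs_t\bigr)=0$. By Lemma \ref{confine},
$N_b$ is then the contribution of the maps into $Z_t$ that have class $b$ in
$V$. The latter does not depend on $\theta$. Therefore
$\langle\Gamma\rangle^{I_t,s_t}_{g,\beta}=\sum_bN_b$ is locally constant in $t$.
\end{proof}

\begin{prop}\label{global}
If $(X,I,\omega)$ is K\"ahler and $s\neq0$ is a global holomorphic 2-form, then
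$\langle\Gamma\rangle^X_{g,\beta}=\langle\Gamma\rangle^{I,s}_{g,\beta}$.
\end{prop}

\begin{proof}
Multiply $s$ by a small constant, chosen so that $\re\int_\beta s=0$. Then $J_s$
is tame on $X$, and all stable maps of class $\beta$ lie in $Z$.
\end{proof}

\section{Normal form along a canonical curve}\label{sec2}

Write $Z=\sum m_iC_i$ with $C_i$ irreducible, and $Z_\red=\sum C_i$.

\begin{dfn}\label{fib}
A canonical pair is {\em fibered\/} if $Z$ is covered by finitely many disjoint
bidisks $B_p=\{|z|<2,\,|w|<1\}$ and a tube $T=S\times\{|v|<r\}$, with
coordinates holomorphic near the closures, such that:
\begin{enumerate}
\item On $\bar B_p$ we have $s=uf\,dz\we dw$, where $u$ has no zeros and $f$ is
a Weierstrass polynomial in $w$ with roots in $|w|<1$. The projection $z$ of
$Z_\red\cap\bar B_p$ is unramified over $z\neq0$. Every $C_i$ meets a bidisk.
\item $S=S\times\{0\}$ is the smooth curve obtained from $Z_\red$ by removing
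the parts $|z|\le\frac12$ of the bidisks. On $T$ we have
\begin{equation}\label{tube}
s=v^m\,\eta\we dv,
\end{equation}
where $\eta$ is a holomorphic 1-form without zeros on $\bar S$, and $m=m_i$
over $C_i$.
\item $T$ meets the bidisks in $O\times\{|v|<r\}$, where
$O=S\cap\bigcup B_p$. There $z$ depends only on the point $x\in O$.
\end{enumerate}
\end{dfn}

The essential condition is the third: the fibers of the tube agree with those
of the bidisks. We obtain it by the dilation $R_t(x,v)=(x,tv)$.

\begin{theorem}\label{normal}
Every canonical pair is joined to a fibered one by a path along which $Z$ does
not change.
\end{theorem}

\begin{proof}
Choose a finite set $P\subset Z$ that contains the singular points of $Z_\red$
and meets every $C_i$. By Weierstrass preparation and rescaling, each $p\in P$
has coordinates satisfying condition 1 on $\{|z|\le4,\,|w|\le1\}$. We take these
sets disjoint.

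The curve $Z_\red\setminus P$ is Stein and its normal bundle is trivial. So it
has a holomorphic tubular neighborhood with coordinates $(x,v)$ \cite{Si}. There
$s=v^mh(x,v)\,\eta\we dv$ with $h(x,0)=1$. Replace $v$ by the coordinate
$\tilde v=v+O(v^2)$ defined by
\begin{equation}\label{norm}
\tilde v^{m+1}=(m+1)\int_0^v\zeta^mh(x,\zeta)\,d\zeta .
\end{equation}
This gives (\ref{tube}).

Near the part $\frac14\le|z|\le4$ of $Z_\red$ there is a second holomorphic
retraction $x'$, along the fibers of $z$. Applying (\ref{norm}) to these fibers
we get coordinates $(x',v')$ in which $s$ again has the form (\ref{tube}). The
transition map $G(x,v)=(x',v')$ is a holomorphic automorphism of the form
(\ref{tube}) near the zero section. Using $z$ as local coordinate on the curve,
we have $x'=x+O(v)$ and $v'=v+O(v^2)$.

Put $G_t=R_t^{-1}GR_t$. This family is smooth on $0\le t\le1$, with
$G_0={\rm id}$ and $G_1=G$. Since $R_t^*s=t^{m+1}s$, every $G_t$ preserves $s$.

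Let $\kappa(x)$ be a cutoff function equal to 1 for $|z|\le\frac52$, and to 0
for $|z|\ge3$ and on the rest of the curve. Define
$$
H_t={\rm id}+\kappa(x)\,(G_t-{\rm id}).
$$
Along $v=0$ the map $H_t$ is the identity and its differential is complex linear
and invertible. So it is a diffeomorphism on a thin tube. Replace $(I,s)$ on this
tube by $H_t^*(I,s)$. Nothing changes where $\kappa$ is locally 0 or 1, so the
result extends by $(I,s)$ to the parts $|z|<\frac94$ of the bidisks. The new
structure $I_t$ equals $I$ along $Z$, hence it is tame near $Z$.

We have obtained a path of canonical pairs. For $t=1$ the map $H_1$ is a
holomorphic chart on the whole tube, in which (\ref{tube}) holds. Over
$\frac12\le|z|\le2$ it is the chart $(x',v')$. This gives condition 3.
\end{proof}

\section{Deformations of multiple components}\label{sec3}

Fix a fibered pair. For $a=(a_0,\dots,a_{m-2})\in\C^{m-1}$ put
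$$
W_a(v)=v^m+a_{m-2}v^{m-2}+\dots+a_0 .
$$
For $m=1$ there are no coefficients and $W_a=v$. If $a\neq0$, then $W_a$ has at
least two distinct roots, because the sum of its roots is zero.

\medskip
{\bf Regluing.}
Let $Q=(Q_p)$ be small bounded holomorphic functions on the bidisks. On the
overlap with $T$ write
$$
s+Q\,dz\we dw=\varphi_x(v)\,\eta\we dv,\qquad x\in O.
$$
The function $\varphi_x$ is uniformly close to $v^m$. Proposition \ref{versal}
gives bounded holomorphic functions $\Lambda(Q):O\to\C^{m-1}$ and $y(x,v)$, with
$y$ close to $v$, such that
\begin{equation}\label{glue}
s+Q\,dz\we dw=W_{\Lambda(Q)(x)}(y)\,\eta\we dy .
\end{equation}
Both depend holomorphically on $Q$ in the supremum norms.

\begin{lem}\label{reglue}
Let $Q(t)$ and $a(t)$ be families of bounded holomorphic functions on the
bidisks and on $S$, continuous in the supremum norms and zero for $t=0$. Assume
that $\Lambda(Q(t))=a(t)|_O$. Then for small $t$ there is a path $(I_t,s_t)$,
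starting at $(I,s)$, that equals
\begin{itemize}
\item $\bigl(I,\,s+Q(t)\,dz\we dw\bigr)$ on the parts $|z|<1$ of the bidisks;
\item $Y_t^*\bigl(I,\,W_{a(t)}(v)\,\eta\we dv\bigr)$ on the tube $|v|<r/4$.
\end{itemize}
Here $Y_t$ is a fiber-preserving embedding close to the identity, and equal to
the identity outside the bidisks.
\end{lem}

\begin{proof}
Let $y_t$ be the function in (\ref{glue}) for $Q(t)$. Take a cutoff $\kappa(x)$
equal to 1 for $|z|\le1$, and to 0 for $|z|\ge\frac32$ and outside the bidisks.
Put $Y_t(x,v)=\bigl(x,\,v+\kappa(x)(y_t-v)\bigr)$.

Over $\frac12<|z|<1$ the map $Y_t$ is holomorphic, and the two prescriptions
agree by (\ref{glue}). The structure $I_t$ is integrable, being locally a
pull-back of $I$. For small $t$ it is close to $I$, hence tame. The form $s_t$
is close to $s$, so its zeros stay near $Z$.
\end{proof}

{\bf The index.}
Let $Z'=Z-Z_\red$, and let ${\cal F}$ be the restriction of the sheaf of
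holomorphic 2-forms to the complex space $Z'$. The divisor $Z$ is canonical, so
the Riemann--Roch and adjunction formulae for embedded compact curves
\cite[Ch.\,II]{BHPV} give
\begin{equation}\label{chi}
\chi({\cal F})=Z\cdot Z'-\tfrac12Z'\cdot(Z'+Z)=\tfrac12\,Z'\cdot Z_\red .
\end{equation}

\begin{prop}\label{index}
If $Z'\cdot Z_\red>0$, there are families $Q(t),a(t)$ as in Lemma \ref{reglue}
with $a(t)\not\equiv0$ for all small $t\neq0$.
\end{prop}

\begin{proof}
In $B_p$ the divisor $Z'$ is given by a Weierstrass polynomial, of some degree
$n_p$. By Weierstrass division, a section of ${\cal F}$ over $B_p$ is uniquely
represented by $Q\,dz\we dw$, where $Q$ is a polynomial in $w$ of degree less
than $n_p$ with coefficients holomorphic in $z$. A section over $T$, or over the
overlap, is uniquely represented by $\sum_{j\le m-2}a_j(x)v^j\,\eta\we dv$.

Let $E_B$, $E_T$, $E_O$ be the Banach spaces of such sections with bounded
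coefficients, over the bidisks, the tube and the overlap. Consider the
holomorphic map
$$
\Phi:E_B\oplus E_T\to E_O,\qquad \Phi(Q,a)=\Lambda(Q)-a|_O,
$$
defined near zero. By Proposition \ref{versal} the differential of $\Lambda$ at
zero is restriction of sections of ${\cal F}$. Thus $d_0\Phi$ is the \v Cech
differential for the cover of $Z'$ by the bidisks and the tube.

For fixed $z$ with $\frac12\le|z|\le2$, this restriction sends the polynomial
$Q(z,\cdot)$ to its jets of order $m-2$ at the points of $Z_\red$ over $z$. By
Hermite interpolation it is an isomorphism $\C^{n_p}\to\C^{n_p}$, and it depends
continuously on $z$. So the two notions of boundedness agree on the overlap.

Global sections of ${\cal F}$ are bounded, because all charts extend beyond
their closures. Hence $\ker d_0\Phi=H^0({\cal F})$.

Suppose that $c\in E_O$ has zero class in $H^1({\cal F})$. By the Mayer--Vietoris
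sequence $c=Q-a$, with $Q$ and $a$ holomorphic but a priori unbounded. The
circles $|z|=2$ lie inside $S$, so $a$ is bounded near them, and therefore $Q$
is bounded. The circles $|z|=\frac12$ lie inside the bidisks, so in the same way
$a$ is bounded. Thus the cokernel of $d_0\Phi$ injects into $H^1({\cal F})$.

We conclude that $d_0\Phi$ is Fredholm, of index at least $\chi({\cal F})$. This
is positive by (\ref{chi}). By the implicit function theorem, $\Phi^{-1}(0)$ is
locally the zero set of a holomorphic map from a neighborhood of zero in the
kernel to the cokernel. So it has positive dimension at zero, and it contains a
non-constant holomorphic arc $(Q(t),a(t))$ through zero.

Finally, for fixed $z$ the values of $\Lambda(Q)$ over $z$ depend only on
$Q(z,\cdot)$. The resulting map $\C^{n_p}\to\C^{n_p}$ has invertible differential
at zero, so it is injective on a ball whose radius is independent of $z$. Hence
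$a(t)\equiv0$ implies $Q(t)\equiv0$. For small $t\ne0$ this does not happen.
\end{proof}

Recall that an effective divisor $Z$ is {\it 1-connected\/} if $D_1\cdot D_2>0$
whenever $Z=D_1+D_2$ with $D_1,D_2$ effective and non-zero.

\begin{theorem}\label{smooth}
A canonical pair whose divisor $Z\neq0$ is 1-connected is joined by a finite
chain of paths to a pair whose divisor is a smooth connected curve homologous to
$Z$.
\end{theorem}

\begin{proof}
By Theorem \ref{normal} we may assume that the pair is fibered.

Consider any path given by Lemma \ref{reglue}, and an effective divisor
$D\le Z_t$ with $t$ small. It lies in a regular neighborhood of $Z$, so it is
homologous to $\sum k_iC_i$. Here $k_i$ is the intersection number of $D$ with a
fiber of $T$ over a point $x\in C_i$ outside the bidisks. Such a fiber is
$I_t$-holomorphic and meets $Z_t$ in the roots of $W_{a(t)(x)}$. Hence
$0\le k_i\le m_i$, with $k_i=m_i$ for $D=Z_t$. If $D\neq0$, then its area is
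positive, so not all $k_i$ vanish.

Consequently $Z_t$ is homologous to $Z$, and each decomposition of $Z_t$ is
homologous to a decomposition of $Z$. In particular $Z_t$ is 1-connected.

Suppose that $Z'\ne0$. Then $Z'\cdot Z_\red>0$, and we take the path given by
Proposition \ref{index}. For $D=Z_t'=Z_t-(Z_t)_\red$ and generic $x$, the number
$m_i-k_i$ counts the distinct roots of $W_{a(t)(x)}$. It is at least 1 for all
$i$, and at least 2 for some $i$. Therefore
$$
\int_{Z_t'}\omega<\int_{Z'}\omega .
$$
Repeat this step, applying Theorem \ref{normal} each time. Every subdivisor that
occurs is homologous to a subdivisor of the initial $Z$. So the area of $Z'$ can
take only finitely many values, and after finitely many steps $Z$ is reduced.

Now $m=1$ everywhere and the condition of Lemma \ref{reglue} is empty. Take
$Q(t)=tu$. In the bidisks the new divisor is $f+t=0$. It is smooth for small
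$t\neq0$, since $f$ has finitely many critical values on $\bar B_p$. In the tube
it is $Y_t^{-1}\{v=0\}$, which is smooth as well. A smooth 1-connected divisor is
connected.
\end{proof}

\noindent{\bf Example.}
Let $U$ be the total space of a line bundle $N$ over a curve $C$ of genus at
least 2, with $N^3=K_C$. Take $s=v^2dz\we dv$, so that $Z=2C$. Then
${\cal F}=N^2$ and $\chi({\cal F})=\frac12\deg N>0$. A section $a$ of $N^2$
replaces $2C$ by the curve $v^2+ta=0$. Here the complex structure does not move.
In general the regluing changes it.

\section{Normal bundle of a smooth canonical curve}\label{sec4}

A {\it spin curve\/} $(D,L)$ is a smooth connected compact curve $D$ with a line
bundle $L$ and an isomorphism $L^2\simeq K_D$. Its parity is $h^0(L)\bmod2$. Let
$v$ be the fiber coordinate in a local frame whose square is $dz$. The form
$$
s_L=v\,dz\we dv=-\tfrac12\,d(v^2dz)
$$
is globally defined on $L$. Together with the complex structure $I_L$ it is a
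canonical pair in the ruled surface ${\mathbb P}(L\oplus\ok)$. Its invariants in
the class $d[D]$, with insertions from $H^*(D)$, are the local invariants of
\cite{LP}. We denote them by $\langle\Gamma\rangle^{D,L}_{g,d}$.

\begin{prop}\label{dilate}
Let the divisor of $(I,s)$ be a smooth connected curve $\iota:D\subset X$. Then
its normal bundle $L$ makes it a spin curve of genus $D\cdot D+1$, and
$$
\langle\Gamma\rangle^{I,s}_{g,d[D]}=\langle\iota^*\Gamma\rangle^{D,L}_{g,d}.
$$
The invariants of $(I,s)$ in all other classes vanish.
\end{prop}

\begin{proof}
The adjunction formula gives $L^2\simeq K_D$ and the genus. By (\ref{norm}) we
have $s=w\,dz\we dw$ in suitable local coordinates. Choose a smooth tubular
neighborhood map $\phi$ from $L$ to $X$, whose differential along $D$ is complex
linear and induces the identity on $L$. In coordinates
$\phi(x,v)=\bigl(x+O(|v|),\,v+O(|v|^2)\bigr)$. Therefore
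$$
(\phi R_t)^*(I,\,t^{-2}s)\longrightarrow(I_L,s_L)\qquad\text{as }t\to0,
$$
smoothly on compact sets. All these structures equal $I_L$ along $D$, so
$\phi^*\omega$ tames them near $D$. Thus $\phi$ carries the family to a path of
canonical pairs in $X$. Apply Proposition \ref{invar} and (V1). The last claim
holds because all maps that contribute have image $D$.
\end{proof}

The parity is detected by the antilinear term of the structure NB-II.

\begin{lem}\label{sign}
If $D$ has genus $h$, then $\langle1\rangle^{D,L}_{h,1}=(-1)^{h^0(L)}$.
\end{lem}

\begin{proof}
The only stable map of genus $h$ and degree 1 is the zero section. Take a metric
for which it is orthogonal to the fibers. We have $J_{s_L}=I_L+A+O(|v|^2)$. In
the dilation limit only the part of $A$ that sends horizontal vectors to
vertical ones survives. So the NB-II structure of $J_{s_L}$ is
$$
\check J(\xi,\zeta)=(i\xi,\ i\zeta+\rho\,\bar v\bar\xi),\qquad\rho=\rho(z)>0,
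$$
and its NB-I structure is $I_L$. By \cite[\S6]{Kr} the normal Cauchy--Riemann
operator is that of $\check J$. It equals $\bar\partial+R$, where
$Rf=-\frac i2\rho\bar f\,d\bar z$.

For any section $f$ of $L$ we have $\int_Dd(f^2dz)=0$. Hence
$$
\int_Df\,(\bar\partial f+\tau Rf)\we dz=
-\frac{i\tau}2\int_D\rho|f|^2\,d\bar z\we dz ,
$$
which is non-zero for $f\neq0$ and $\tau>0$. So the operators
$\bar\partial+\tau R$, $\tau>0$, are injective. They have index zero, so they are
invertible and have one and the same sign. In particular the zero section is
regular.

The same identity shows that $R$ induces an antilinear isomorphism from $H^0(L)$
to $H^1(L)=H^0(L)^*$. For small $\tau$ the sign of $\bar\partial+\tau R$ is the
sign of the determinant of this map in the complex orientations. That sign is
$(-1)^{h^0(L)}$.
\end{proof}

\section{Surfaces of general type and the Kiem--Li conjecture}\label{sec5}

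Let $X$ now be a minimal surface of general type with $p_g>0$, and $\omega$ a
K\"ahler form. We use two known facts. Every canonical curve on $X$ is
1-connected \cite[\S VII.6]{BHPV}. By Taubes' theorem $SW=Gr$ \cite{T} and
Witten's computation \cite{Wi},
\begin{equation}\label{taubes}
\langle1\rangle^X_{K^2+1,\,K}=(-1)^{\chi(\ok_X)};
\end{equation}
see also \cite{MP}.

\begin{theorem}\label{main}
There exist a spin curve $(D,L)$ of genus $K^2+1$ and parity $\chi(\ok_X)$, and
a smooth embedding $\iota:D\to X$ representing $K$, such that for all
$g,n,\Gamma$ and all $\beta\neq0$:
\begin{enumerate}
\item $\langle\Gamma\rangle^X_{g,\beta}=0$ unless $\beta=dK$ with an integer
$d>0$.
\item $\langle\Gamma\rangle^X_{g,dK}=\langle\iota^*\Gamma\rangle^{D,L}_{g,d}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take any non-zero holomorphic 2-form $s$. By Proposition \ref{global} the
invariants of $X$ are those of the pair $(I,s)$. Theorem \ref{smooth} joins this
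pair to one whose divisor $D$ is smooth, connected and homologous to $K$. By
Proposition \ref{invar} the invariants do not change. Proposition \ref{dilate}
gives both formulae and the genus. The parity follows by comparing Lemma
\ref{sign} with (\ref{taubes}).
\end{proof}

\begin{cor}
The invariants of $X$ in non-zero classes vanish if some $\gamma_i$ has degree 3
or 4. The others are given by universal expressions in $K^2$, the parity of
$\chi(\ok_X)$, the numbers $K\cdot\gamma_i$ for $\gamma_i\in H^2(X)$, and the
numbers $K\cdot\gamma_i\gamma_j$ for $\gamma_i,\gamma_j\in H^1(X)$.

In particular, an orientation-preserving homotopy equivalence between two such
surfaces that matches their canonical classes identifies all these invariants.
\end{cor}

\begin{proof}
Classes of degree greater than 2 restrict to zero on $D$. By Proposition
\ref{invar} the invariants of $(D,L)$ are constant in families of spin curves.
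Spin curves of given genus $h$ and parity form a connected family \cite{At}. Its
monodromy on $H^1(D)$ has finite index in ${\rm Sp}(2h,\Z)$, so it is Zariski
dense. By the first fundamental theorem of invariant theory, classes of degree 1
enter only through the pairings
$\int_D\iota^*(\gamma_i\gamma_j)=K\cdot\gamma_i\gamma_j$.

For the last claim note that $\chi(\ok_X)$ is a quarter of the sum of the Euler
characteristic and the signature.
\end{proof}

The formulae of \cite{MP} were proved for spin curves in \cite{KL2,L2}. So they
now hold for every $X$ as above. Let $\langle\ \rangle^\bullet$ denote invariants
with possibly disconnected domain and no contracted connected component. The
genus is fixed by the dimension.

\begin{cor}
For $\gamma_1,\dots,\gamma_n\in H^2(X)$ we have
\begin{align*}
\Bigl\langle\prod_i\tau_{k_i}(\gamma_i)\Bigr\rangle^\bullet_{K}
&=(-1)^{\chi(\ok_X)}\prod_i(K\cdot\gamma_i)\frac{k_i!}{(2k_i+1)!}(-2)^{-k_i},\\
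\Bigl\langle\prod_i\tau_{k_i}(\gamma_i)\Bigr\rangle^\bullet_{2K}
&=(-1)^{\chi(\ok_X)}\,2^{K^2+n}
\prod_i(K\cdot\gamma_i)\frac{k_i!}{(2k_i+1)!}(-2)^{k_i}.
\end{align*}
\end{cor}

\begin{rk}
Minimality is not a real restriction. Any iterated blow-up of $X$ is deformation
equivalent to a blow-up at distinct points outside $Z$. Its canonical curve is
the disjoint union of $Z$ and the exceptional spheres. So its invariants are the
sum of those of $(D,L)$ and those of one copy of $(\C P^1,\ok(-1))$ for each
sphere.
\end{rk}

\noindent{\bf Example.}
Let $F$ be the Fermat curve $x^7+y^7=1$, and $\epsilon=e^{2\pi i/7}$. Let
$(j,k)\in(\Z/7)^2$ act on $F\times F$ by
$$
(x,y;\,x',y')\mapsto
(\epsilon^jx,\ \epsilon^ky;\ \epsilon^{-j-3k}x',\ \epsilon^{-2j-4k}y').
$$
The elements with fixed points on the first factor are the multiples of $(1,0)$,
$(0,1)$ and $(1,1)$. The non-zero ones have no fixed points on the second factor,
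so the action is free. The quotient $X$ is a Beauville surface with $K^2=32$ and
$\chi(\ok_X)=4$. It is rigid \cite{Ca}.

The forms $\omega_{ab}=x^{a-1}y^{b-7}dx$, with $a,b\ge1$ and $a+b\le6$, are a
basis of $H^0(K_F)$. The product $\omega_{ab}\we\omega_{a'b'}$ is invariant iff
$a\equiv a'+2b'$ and $b\equiv3a'+4b'$ modulo 7. The solutions are
$$
(a,b;\,a',b')=(4,2;\,1,5),\quad(1,4;\,2,3),\quad(3,1;\,2,4).
$$
In all three $b'\ge3$, so every holomorphic 2-form vanishes at least twice along
$y'=0$. Thus neither $X$ nor any deformation of it has a reduced canonical curve.
By Theorem \ref{main} its invariants are those of an even spin curve of genus 33.

\appendix
\section{A 1-form near a multiple zero}\label{appA}

The following is the versality of the standard unfolding of the singularity
$v^{m+1}$ \cite{AGV}. We include a proof because we need it with uniform norms.
Let $H$ be the Banach algebra of bounded holomorphic functions on the disk
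$|v|<r$.

\begin{prop}\label{versal}
Let $m\ge1$. On a neighborhood of $v^m$ in $H$ there is a holomorphic map
$\varphi\mapsto(a,y)\in\C^{m-1}\times H$, sending $v^m$ to $(0,v)$, such that
$$
\varphi(v)\,dv=W_a(y)\,dy .
$$
The differential of $\varphi\mapsto a$ at $v^m$ assigns to a function its Taylor
coefficients of orders $0,\dots,m-2$.
\end{prop}

\begin{proof}
Let $\widetilde W_a$ be the primitive of $W_a$ that vanishes at zero. Consider
the polynomial map
$$
(a,y)\mapsto\widetilde W_a(y)-\widetilde W_a(y(0))
$$
from $\C^{m-1}\times H$ to the space of functions in $H$ that vanish at zero. Its
differential at $(0,v)$ is
$$
(\dot a,\dot y)\mapsto\sum_{j=0}^{m-2}\frac{\dot a_j}{j+1}\,v^{j+1}+v^m\dot y .
$$
By Taylor's formula and the maximum principle this is an isomorphism. Apply the
local inverse to $\int_0^v\varphi$ and differentiate in $v$. The differential of
$a$ is read from the last formula.
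\end{proof}

\begin{thebibliography}{BHPV}
\small

\bibitem[AGV]{AGV} V.\,I. Arnold, S.\,M. Gusein-Zade, A.\,N. Varchenko,
{\it Singularities of differentiable maps}, Vol.~I, Birkh\"auser (1985).

\bibitem[At]{At} M. Atiyah, {\it Riemann surfaces and spin structures},
Ann. Sci. \'Ecole Norm. Sup. {\bf 4} (1971).

\bibitem[BHPV]{BHPV} W. Barth, K. Hulek, C. Peters, A. Van de Ven,
{\it Compact complex surfaces}, 2nd ed., Springer (2004).

\bibitem[Ca]{Ca} F. Catanese, {\it Fibred surfaces, varieties isogenous to a
product and related moduli spaces}, Amer. J. Math. {\bf 122} (2000).

\bibitem[DW]{DW} A. Doan, T. Walpuski, {\it Castelnuovo's bound and rigidity in
almost complex geometry}, arXiv:1809.04731.

\bibitem[IP]{IP} E.-N. Ionel, T.\,H. Parker, {\it The Gopakumar--Vafa formula for
symplectic manifolds}, Ann. of Math. {\bf 187} (2018); arXiv:1306.1516.

\bibitem[KL1]{KL1} Y.-H. Kiem, J. Li, {\it Gromov--Witten invariants of varieties
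with holomorphic 2-forms}, arXiv:0707.2986.

\bibitem[KL2]{KL2} Y.-H. Kiem, J. Li, {\it Low degree GW invariants of spin
surfaces}, Pure Appl. Math. Q. {\bf 7} (2011); {\it Low degree GW invariants of
surfaces II}, Sci. China Math. {\bf 54} (2011).

\bibitem[Kr]{Kr} B.\,S. Kruglikov, {\it Tangent and normal bundles in almost
complex geometry}, arXiv preprint (2003).

\bibitem[L1]{L1} J. Lee, {\it Family Gromov--Witten invariants for K\"ahler
surfaces}, Duke Math. J. {\bf 123} (2004).

\bibitem[L2]{L2} J. Lee, {\it Sum formulas for local Gromov--Witten invariants of
spin curves}, Trans. Amer. Math. Soc. {\bf 365} (2013).

\bibitem[LP]{LP} J. Lee, T.\,H. Parker, {\it A structure theorem for the
Gromov--Witten invariants of K\"ahler surfaces}, J. Differential Geom. {\bf 77}
(2007).

\bibitem[LT]{LT} J. Li, G. Tian, {\it Comparison of algebraic and symplectic
Gromov--Witten invariants}, Asian J. Math. {\bf 3} (1999).

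\bibitem[MP]{MP} D. Maulik, R. Pandharipande, {\it New calculations in
Gromov--Witten theory}, Pure Appl. Math. Q. {\bf 4} (2008).

\bibitem[P]{P} J. Pardon, {\it An algebraic approach to virtual fundamental
cycles on moduli spaces of pseudo-holomorphic curves}, Geom. Topol. {\bf 20}
(2016).

\bibitem[Si]{Si} Y.-T. Siu, {\it Every Stein subvariety admits a Stein
neighborhood}, Invent. Math. {\bf 38} (1976).

\bibitem[T]{T} C.\,H. Taubes, {\it Seiberg--Witten and Gromov invariants for
symplectic 4-manifolds}, International Press (2000).

\bibitem[Wi]{Wi} E. Witten, {\it Monopoles and four-manifolds}, Math. Res. Lett.
{\bf 1} (1994).

\end{thebibliography}

\end{document}
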